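\documentclass[12pt]{report}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[chapter]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{discussion}[theorem]{Discussion}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\End}{End}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\bV}{\mathbf{V}}

\title{On the finite F-representation type of\\ del Pezzo surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\chapter*{Abstract}

Let $X$ be a smooth del Pezzo surface over an algebraically closed field of characteristic $p>0$. We prove that if the degree of $X$ is at most four, then $F_*^e\cO_X$ has an indecomposable direct summand of rank at least $e-3$. Together with a theorem of Hara, this shows that a del Pezzo surface has global finite F-representation type if and only if its degree is at least five. It also shows that no section ring of a del Pezzo surface of degree at most four has finite F-representation type (FFRT). In particular, the cone over a smooth cubic surface never has FFRT. There is no restriction on $p$, and the surface need not be general. The proof uses the matrices which represent multiplication by a polynomial on $F_*^e(K[x,y,z])$ to describe long chains of morphisms between Frobenius direct images. As a further application, we prove for $p\geq n+1$ that a section ring of the blow-up of $\PP^n$ at $r$ points in linearly general position has FFRT if and only if $r\leq n+2$.

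\tableofcontents

\chapter{Introduction}

This chapter fixes our conventions and describes the results, together with the earlier work that they continue.

\section{Notation}

The letter $K$ denotes an algebraically closed field of characteristic $p>0$, and $q=p^e$. Varieties are integral and defined over $K$, and $F$ is the absolute Frobenius map. If $\cM$ is a sheaf and $D$ is a Cartier divisor, then $\cM(D)=\cM\otimes\cO(D)$. The degree $d$ part of a graded ring $T$ is written $T_d$.

A section ring of a normal projective variety $X$ is a ring $\bigoplus_{n\geq0}H^0(X,\cO(nA))$ where $A$ is an ample Cartier divisor. A del Pezzo surface is a smooth projective surface whose anticanonical divisor is ample, and its degree is the self-intersection number of that divisor.

\section{Outline of the paper}

K.~Smith and M.~Van den Bergh \cite{SV} introduced rings of finite F-representation type (FFRT) in order to study differential operators, and Y.~Yao \cite{Y} extended the notion to arbitrary Noetherian rings. N.~Hara \cite{H2} considered the global version (GFFRT), which asks that the sheaves $F_*^e\cO_X$ have only finitely many indecomposable summands in all. Smooth projective toric varieties \cite{Th} and smooth quadrics \cite{Ac} have GFFRT, and so do the Grassmannians of planes in large enough characteristic \cite{RSV}. Hara proved that the del Pezzo surface of degree five has GFFRT. Since the del Pezzo surfaces of larger degree are toric, this leaves the degrees one to four.

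The published negative results do not decide these cases. Hara and R.~Ohkawa \cite{HO} treat normal graded rings of dimension two. D.~Mallory \cite{M2} rules out FFRT for the section rings of many non-Fano varieties by showing that they have no differential operators of negative degree. For a cone over a del Pezzo surface, however, such operators exist as soon as the cone is strongly F-regular, although they may be missing in characteristic zero \cite{M1}. A.~Singh and I.~Swanson \cite{SS} found an F-regular hypersurface without FFRT, but it has dimension seven and its singularity is not isolated. In this paper we settle the remaining degrees, in every characteristic.

Our maps can be written in the notation of the thesis of K.~Alhazmy \cite{Al}. For a polynomial $f$, he writes multiplication by $f$ on the free module $F_*^e(S)$ as a matrix $M(f,e)$, and he studies FFRT through the matrix factorization $(M(f,e),M(f^{q-1},e))$ of $f$. There the matrices serve to present modules. Here they serve to describe morphisms.

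Chapter \ref{ch2} recalls these matrices and the results that we quote. It also contains a lemma on pairs of linear maps, which turns a long chain of morphisms into a large indecomposable summand. The subspaces used in that lemma are the classical Wong sequences \cite{W}, and the argument is in the spirit of the Harada--Sai lemma \cite{HaS}.

In Chapter \ref{ch3} we work on the blow-up $X$ of the plane at five points. If $\ell$ is the equation of the line through two of them, then one row of a product $M(\ell^{p-1},1)M(g,1)$ defines a morphism $\alpha\colon F_*\cO(-L)\to\cO(-L)$, where $L$ is the corresponding curve on $X$. We choose $g$ so that $\alpha$ behaves in opposite ways at the two points (Proposition \ref{maps}).

In Chapter \ref{ch4} we iterate $\alpha$ and prove that $F_*^e\cO_X$ has an indecomposable summand of rank at least $e-3$ (Theorem \ref{main}). It follows that a del Pezzo surface has GFFRT if and only if its degree is at least five, and that in degree at most four none of its section rings has FFRT (Theorem \ref{dP}). We then draw consequences for hypersurfaces and for differential operators, and we treat the blow-ups of $\PP^n$ (Theorem \ref{Pn}).

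\chapter{Preliminaries}\label{ch2}

The first section of this chapter collects definitions and known results. The second contains the linear algebra needed in Chapter \ref{ch4}.

\section{General Background}

\subsection{Finite F-representation type}

Coherent sheaves on a projective variety satisfy the Krull--Schmidt theorem, and so do finitely generated graded modules over a finitely generated graded $K$-algebra $R=K\oplus R_1\oplus\cdots$.

\begin{definition}\label{def}
\begin{enumerate}
\item[(a)] A graded ring $R$ as above has FFRT if, up to isomorphism and shift of degrees, only finitely many indecomposable graded modules are direct summands of the modules $F_*^e(R)$, $e\geq1$. For complete local rings the definition is the same without the gradings.
\item[(b)] A projective variety $X$ has GFFRT if, up to isomorphism, only finitely many indecomposable sheaves are direct summands of the sheaves $F_*^e\cO_X$, $e\geq1$.
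\end{enumerate}
\end{definition}

\begin{proposition}\label{known}
Let $R$ be a graded ring as above.
\begin{enumerate}
\item[(a)] \cite[Section 2]{HS} $R$ has FFRT if and only if its completion at the homogeneous maximal ideal has FFRT.
\item[(b)] \cite[Lemma 3.1.5]{SV} The $\mathbb Q$-graded modules $F_*^e(R)$ are generated in degrees which lie in a bounded interval independent of $e$.
\item[(c)] \cite[Proposition 3.1.6]{SV} If $R$ is a graded subring and a direct summand of a graded ring with FFRT, then $R$ has FFRT.
\item[(d)] \cite[Theorem 1.4]{RSV} The Pl\"ucker ring of $\mathrm{Gr}(2,m)$, $m\geq4$, has FFRT if $p\geq\max\{m-2,3\}$.
\end{enumerate}
\end{proposition}

\begin{remark}\label{ringtovar}
If a section ring $R$ of $X$ has FFRT, then $X$ has GFFRT. Indeed, $\bigoplus_nF_*^e(R_{qn})$ is a $\mathbb Z$-graded direct summand of $F_*^e(R)$, and its associated sheaf is $F_*^e\cO_X$. Its indecomposable summands are finite in number up to shift, and only finitely many shifts can occur by Proposition \ref{known}(b).
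\end{remark}

We shall use without comment the projection formula
$$H^i\big(X,(F_*^e\cM)(D)\big)=H^i\big(X,\cM(qD)\big).$$

\subsection{The matrix of relations}

\begin{discussion}\label{matrix}
Let $S=K[x,y,z]$. The $S$-module $F_*^e(S)$ is free on the monomials whose exponents are all less than $q$. For $G\in S$, the matrix of relations $M(G,e)$ is the matrix of the map $F_*^e(s)\mapsto F_*^e(Gs)$ in this basis \cite[Section 5.1]{Al}. It satisfies
$$M(GG',e)=M(G,e)M(G',e)\qquad\text{and}\qquad M(t^q,e)=tI.$$
In particular $(M(t,e),M(t^{q-1},e))$ is a matrix factorization of $t$.

The row of $M(G,e)$ indexed by $(xyz)^{q-1}$ is an $S$-linear map $F_*^e(S)\to S$. We regard it as an additive map $\theta_G^e\colon S\to S$. The two identities above give
\begin{equation}\label{rules}
\theta_G^e(s)=\theta_1^e(Gs)\qquad\text{and}\qquad\theta_G^e(t^qs)=t\,\theta_G^e(s).
\end{equation}
The map $\theta_1^e$ sends forms of degree $qd+3(q-1)$ to forms of degree $d$. On a form of degree $3(q-1)$, its value is the $q$-th root of the coefficient of $(xyz)^{q-1}$. We extend $\theta_G^e$ to the fraction field by $\theta_G^e(s/t)=\theta_G^e(st^{q-1})/t$.
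\end{discussion}

\begin{remark}\label{plane}
The basis monomials whose degree is divisible by $q$ have degree $0$, $q$ or $2q$, and only one has degree $0$. Hence
$$F_*^e\cO_{\PP^2}\cong\cO\oplus\cO(-1)^{\oplus a}\oplus\cO(-2)^{\oplus b}$$
for some $a,b\geq0$.
\end{remark}

\section{Technical Lemmas}

\begin{notation}
A \emph{pencil} $\bV=(V,W,\xi_1,\xi_2)$ consists of two finite dimensional $K$-vector spaces and two linear maps $\xi_1,\xi_2\colon V\to W$. A morphism $u\colon\bV\to\bV'$ consists of linear maps $V\to V'$ and $W\to W'$, both denoted by $u$, which commute with $\xi_1$ and with $\xi_2$. We define subspaces of $V$ by
$$A_0(\bV)=0,\qquad A_{n+1}(\bV)=\xi_2^{-1}\big(\xi_1A_n(\bV)\big).$$
They form an increasing chain with $A_1(\bV)=\Ker\xi_2$. Every morphism $\bV\to\bV'$ maps $A_n(\bV)$ into $A_n(\bV')$.
\end{notation}

\begin{lemma}\label{wong}
Let $\bV$ be a pencil.
\begin{enumerate}
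\item[(a)] If $u\colon\bV\to\bV'$ vanishes on $\Ker\xi_2$, then $u(A_{n+1}(\bV))\subseteq A_n(\bV')$ for all $n\geq0$.
\item[(b)] If $\xi_1$ and $\xi_2$ are surjective and $n\geq\dim V$, then $\Ker\xi_1\subseteq A_n(\bV)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The case $n=0$ is the hypothesis. Let $n\geq1$ and $v\in A_{n+1}(\bV)$, so that $\xi_2v=\xi_1v'$ with $v'\in A_n(\bV)$. By induction $u(v')\in A_{n-1}(\bV')$. Since $\xi_2u(v)=\xi_1u(v')$, we obtain $u(v)\in A_n(\bV')$.

(b) The chain is constant from its first repetition on, so $A=A_n(\bV)$ satisfies $A=\xi_2^{-1}(\xi_1A)$. As $\xi_2$ is surjective, $\dim A=\dim\xi_1A+\dim\Ker\xi_2$. Therefore
$$\dim(A\cap\Ker\xi_1)=\dim\Ker\xi_2=\dim V-\dim W=\dim\Ker\xi_1,$$
where the last equality uses the surjectivity of $\xi_1$.
\end{proof}

\begin{corollary}\label{chain}
Consider morphisms of pencils
$$\bV\longrightarrow\bV_n\xrightarrow{\ u_n\ }\bV_{n-1}\longrightarrow\cdots\xrightarrow{\ u_1\ }\bV_0,$$
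and assume the following.
\begin{enumerate}
\item[(a)] The maps $\xi_1$ and $\xi_2$ of $\bV$ are surjective.
\item[(b)] Each $u_i$ vanishes on the subspace $\Ker\xi_2$ of $\bV_i$.
\item[(c)] The composite $\bV\to\bV_0$ does not vanish on $\Ker\xi_1$.
\end{enumerate}
Then every direct sum decomposition of $\bV$ has a summand whose first space has dimension at least $n+1$.
\end{corollary}

\begin{proof}
Otherwise Lemma \ref{wong}(b) applies to each summand and gives $\Ker\xi_1\subseteq A_n(\bV)$. This space is mapped into $A_n(\bV_n)$, and then into $A_0(\bV_0)=0$ by Lemma \ref{wong}(a). This contradicts (c).
\end{proof}

\chapter{Matrices of relations on a blow-up of the plane}\label{ch3}

In this chapter we turn rows of matrices of relations into morphisms of sheaves. The following notation stays in force until the end of Section \ref{secmain}.

\begin{notation}\label{N}
Let $P_1,\dots,P_5$ be distinct points of $\PP^2$. We assume that no three of $P_1,P_3,P_4,P_5$ are collinear, and that no three of $P_2,P_3,P_4,P_5$ are collinear. We choose the coordinates $x,y,z$ so that $P_3,P_4,P_5$ are the coordinate points. Then all coordinates of $P_1$ and $P_2$ are nonzero.

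Let $\sigma\colon X\to\PP^2$ be the blow-up of the five points, with exceptional curves $E_1,\dots,E_5$, and put $\cO(H)=\sigma^*\cO(1)$. For a divisor $D$ on $X$, we identify the sections of $\cO(D+dH)$ with the homogeneous rational functions $s$ of degree $d$ in $x,y,z$ such that $\sigma^*\Div(s)+D\geq0$.

Let $\ell$ be a nonzero linear form vanishing at $P_1$ and $P_2$, and put
$$L=\sigma^*\Div(\ell)-E_1-E_2.$$
This is an effective divisor. For $j=1,2$, let $T^{(j)}\subseteq S$ be the polynomial ring in two variables generated by the linear forms which vanish at $P_j$. Thus $T^{(j)}_d$ is the space of forms of degree $d$ with multiplicity at least $d$ at $P_j$. Note that $\ell\in T^{(1)}\cap T^{(2)}$.
\end{notation}

\section{A row of $M(G,e)$ as a morphism of sheaves}

\begin{proposition}\label{extend}
Let $G$ be a nonzero form of degree $3(q-1)$, and put
$$\Delta_G=\sigma^*\Div(G)-(q-1)(E_1+\dots+E_5).$$
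If $D$ and $D'$ are divisors on $X$ with $\Delta_G\geq D-qD'$, then $\theta_G^e$ defines a morphism of $\cO_X$-modules
$$F_*^e\cO(D)\longrightarrow\cO(D').$$
For every $i\geq0$, the induced map
$$H^0\big(X,(F_*^{i+e}\cO(D))(H)\big)\longrightarrow H^0\big(X,(F_*^{i}\cO(D'))(H)\big)$$
is the restriction of $\theta_G^e$ to homogeneous rational functions of degree $p^{i+e}$.
\end{proposition}

\begin{proof}
By Discussion \ref{matrix}, $\theta_G^e$ sends homogeneous rational functions of degree $qd$ to those of degree $d$. In particular it maps the function field of $X$ to itself. Let $\Gamma$ be a prime divisor on $X$, let $v$ be its valuation, and let $\delta$ be the coefficient of $\Gamma$ in $\Delta_G$. We claim that
\begin{equation}\label{val}
v(\theta_G^e(s))\geq\left\lfloor\frac{v(s)+\delta}{q}\right\rfloor
\end{equation}
for every homogeneous rational function $s$. By (\ref{rules}), multiplying $s$ by $t^q$ adds $v(t)$ to both sides. So we may assume that $s$ is a form.

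Suppose that $\Gamma$ is the strict transform of the curve defined by an irreducible form $\gamma$. Then $\delta=v(G)$, and (\ref{val}) follows from $\theta_1^e(\gamma^{qn}S)\subseteq\gamma^nS$.

Suppose that $\Gamma=E_j$. Then $v$ is the order with respect to the ideal $I$ of $P_j$, and $\delta=v(G)-(q-1)$. Since $I$ is generated by two linear forms, $I^{qn+q-1}\subseteq(I^n)^{[q]}$. Hence $\theta_1^e(I^{qn+q-1})\subseteq I^n$, and (\ref{val}) follows again.

Now let $a$ and $a'$ be the coefficients of $\Gamma$ in $D$ and $D'$. If $v(s)\geq-a$, then $v(s)+\delta\geq-qa'$, and so $v(\theta_G^e(s))\geq-a'$. This gives the morphism, which is $\cO_X$-linear by (\ref{rules}). The last assertion follows from (\ref{rules}) and the projection formula.
\end{proof}

\section{Two morphisms attached to the line through $P_1$ and $P_2$}

The first morphism below is built from $M(\ell^{p-1},1)$, the partner of $M(\ell,1)$ in the matrix factorization of $\ell$. This factor is the reason why it preserves $\cO(-L)$, and can therefore be iterated.

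\begin{proposition}\label{maps}
There exist morphisms
$$\alpha\colon F_*\cO(-L)\longrightarrow\cO(-L)\qquad\text{and}\qquad\varphi\colon F_*^2\cO_X\longrightarrow\cO(-L),$$
both of the form described in Proposition \ref{extend}, with the following properties.
\begin{enumerate}
\item[(a)] $\alpha\big(\ell\,T^{(2)}_{p^i-1}\big)=0$ for all $i\geq1$.
\item[(b)] $\alpha(\ell s_1)=\ell$ for some $s_1\in T^{(1)}_{p-1}$.
\item[(c)] $\varphi(s_0)=\ell$ for some $s_0\in T^{(1)}_{p^2}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Since $P_1\neq P_2$, the space $T^{(1)}_{p-1}$ is not contained in $T^{(2)}_{p-1}$. Choose a linear functional $\lambda$ on $S_{p-1}$ which vanishes on $T^{(2)}_{p-1}$ and takes the value $1$ at some $s_1\in T^{(1)}_{p-1}$. Put
$$g=\sum_m\lambda(m)\,\frac{(xyz)^{p-1}}{m},$$
where $m$ runs over the monomials of degree $p-1$. For $s\in S_{p-1}$, the coefficient of $(xyz)^{p-1}$ in $gs$ is $\lambda(s)$.

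The form $g$ has degree $2(p-1)$, and no variable occurs in it with exponent larger than $p-1$. Hence $g$ has multiplicity at least $p-1$ at $P_3,P_4,P_5$. For $G=\ell^{p-1}g$ it follows that $\Delta_G\geq(p-1)L$. Proposition \ref{extend}, with $D=D'=-L$, gives the morphism $\alpha=\theta_G^1$. For $s\in S_{p-1}$ and $t\in S$, equation (\ref{rules}) yields
\begin{equation}\label{alpha}
\alpha(\ell st^p)=\theta_1^1(\ell^pt^pgs)=\lambda(s)^{1/p}\,\ell t.
\end{equation}
This proves (b).

To prove (a), write $T^{(2)}=K[u,w]$ and consider a monomial $u^aw^b$ of degree $p^i-1$. The remainders of $a$ and $b$ modulo $p$ add up to $p-1$. Thus every element of $T^{(2)}_{p^i-1}$ is a sum of products $st^p$ with $s\in T^{(2)}_{p-1}$, and (\ref{alpha}) applies.

For (c), put $Q=p^2$ and $g'=xy^{Q-2}z^{Q-2}$. The multiplicities of $g'$ at the coordinate points are $2Q-4$, $Q-1$ and $Q-1$. All three are at least $Q-1$, because $Q\geq4$. Hence $G'=\ell^Qg'$ is a form of degree $3(Q-1)$ with $\Delta_{G'}\geq QL$. Proposition \ref{extend}, with $D=0$ and $D'=-L$, gives the morphism $\varphi=\theta_{G'}^2$.

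Write $P_1=(a:1:b)$, where $a\neq0$, and let
$$s=(x-ay)^{Q-1}(z-by)\in T^{(1)}_Q.$$
The coefficient of $(xyz)^{Q-1}$ in $g's$ equals the coefficient of $x^{Q-2}yz$ in $s$, which is $-(Q-1)a=a$. Therefore $\varphi(s)=a^{1/Q}\ell$, and we take $s_0=s/a$.
\end{proof}

\chapter{On the FFRT of del Pezzo surfaces}\label{ch4}

We attach a pencil to every vector bundle on $X$, and we apply Corollary \ref{chain} to the morphisms of Chapter \ref{ch3}.

\section{The pencil of a vector bundle}

We continue with Notation \ref{N}. For $j=1,2$ put
$$B=2H-E_1-\dots-E_5,\qquad B_j=B+E_j,\qquad H_j=H-E_j.$$

\begin{lemma}\label{vanish}
Let $n\geq0$ and $j\in\{1,2\}$. Then
\begin{enumerate}
\item[(a)] $H^1(X,\cO(nH_j))=H^1(X,\cO(nB_j))=0$, and
\item[(b)] $H^0(X,\cO(nB_2-L))=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The class $H_j$ contains the strict transform of a line through $P_j$ which misses the other four points. Those four points are in general position, so the conics through them form a pencil with no other base point and with three singular members. Hence $B_j$ contains the strict transform of a smooth conic which misses $P_j$. In both cases the class contains a smooth rational curve $\Gamma$ with $\Gamma^2=0$. The exact sequences
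$$0\to\cO((n-1)\Gamma)\to\cO(n\Gamma)\to\cO_\Gamma\to0$$
and the vanishing of $H^1(X,\cO_X)$ give the result by induction on $n$.

(b) By the proof of (a), $B_2$ is nef and $B_2^2=0$. Moreover
$$L\cdot B_2=(H-E_1-E_2)\cdot(2H-E_1-E_3-E_4-E_5)=1.$$
So $(nB_2-L)\cdot B_2=-1$, and $nB_2-L$ is not linearly equivalent to an effective divisor.
\end{proof}

\begin{discussion}\label{pencil}
Since $H\cdot E_j=B_j\cdot E_j=0$, there are exact sequences
$$0\to\cO(H_j)\to\cO(H)\to\cO_{E_j}\to0,\qquad 0\to\cO(B)\to\cO(B_j)\to\cO_{E_j}\to0,$$
which we fix once and for all. Tensoring them with a vector bundle $\cM$ gives exact sequences
\begin{gather}
0\to H^0(\cM(H_j))\to H^0(\cM(H))\xrightarrow{\ \rho_j\ }H^0(\cM|_{E_j})\to H^1(\cM(H_j)),\label{seq1}\\
H^0(\cM(B_j))\to H^0(\cM|_{E_j})\xrightarrow{\ \partial_j\ }H^1(\cM(B))\to H^1(\cM(B_j)).\label{seq2}
\end{gather}
We define the pencil $\bV(\cM)$ by
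$$V=H^0(X,\cM(H)),\qquad W=H^1(X,\cM(B)),\qquad\xi_j=\partial_j\rho_j.$$
Then $\cM\mapsto\bV(\cM)$ is an additive functor from vector bundles on $X$ to pencils.
\end{discussion}

\begin{remark}
This construction is suggested by the derived category of an intersection of two quadrics in $\PP^4$; see \cite{Ku}. The extensions of $\cO(H)$ by $\cO(B)$ play the role of the spinor bundles of the quadrics through the surface, and $\xi_1,\xi_2$ correspond to two singular quadrics. Our proofs do not use this interpretation.
\end{remark}

\begin{proposition}\label{props}
Let $e\geq1$.
\begin{enumerate}
\item[(a)] In $\bV(F_*^e\cO_X)$, the maps $\xi_1$ and $\xi_2$ are surjective, and $T^{(1)}_q\subseteq\Ker\xi_1$.
\item[(b)] In $\bV(F_*^e\cO(-L))$, we have $\Ker\xi_2\subseteq\ell\,T^{(2)}_{q-1}$.
\item[(c)] If $\cN$ is a direct summand of $F_*^e\cO_X$, then $\dim H^0(X,\cN(H))\leq\rk\cN+2$.
\end{enumerate}
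\end{proposition}

\begin{proof}
The sheaves in question are vector bundles because $X$ is smooth.

(a) For $\cM=F_*^e\cO_X$, the last terms of (\ref{seq1}) and (\ref{seq2}) are $H^1(\cO(qH_j))$ and $H^1(\cO(qB_j))$. They vanish by Lemma \ref{vanish}(a), so $\rho_j$ and $\partial_j$ are surjective. Furthermore $\Ker\rho_1=H^0(\cO(qH_1))=T^{(1)}_q$.

(b) For $\cM=F_*^e\cO(-L)$, the first term of (\ref{seq2}) with $j=2$ is $H^0(\cO(qB_2-L))$, which vanishes by Lemma \ref{vanish}(b). Thus $\partial_2$ is injective, and
$$\Ker\xi_2=\Ker\rho_2=H^0(X,\cO(qH_2-L)).$$
An element of this space is a form of degree $q$ which is divisible by $\ell$ and has multiplicity at least $q$ at $P_2$. Hence it lies in $\ell\,T^{(2)}_{q-1}$.

(c) The sheaf $\sigma_*\cN$ is a direct summand of $\sigma_*F_*^e\cO_X=F_*^e\cO_{\PP^2}$. By Remark \ref{plane} it is a direct sum of $\rk\cN$ line bundles among $\cO$, $\cO(-1)$, $\cO(-2)$, and $\cO$ occurs at most once. Now use $H^0(X,\cN(H))=H^0(\PP^2,(\sigma_*\cN)(1))$.
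\end{proof}

\section{$F_*^e\cO_X$ has a summand of rank at least $e-3$}\label{secmain}

\begin{theorem}\label{main}
Let $X$ be as in Notation \ref{N}, and let $X'$ be a normal projective surface with a birational morphism $\tau\colon X'\to X$. For every $e\geq3$, the sheaf $F_*^e\cO_{X'}$ has an indecomposable direct summand of rank at least $e-3$. In particular, $X'$ does not have GFFRT.
\end{theorem}

\begin{proof}
Assume first that $X'=X$. Put $n=e-2$ and $\cM_i=F_*^i\cO(-L)$. Proposition \ref{maps} gives morphisms
$$F_*^e\cO_X\xrightarrow{\ F_*^n\varphi\ }\cM_n\xrightarrow{\ F_*^{n-1}\alpha\ }\cM_{n-1}\longrightarrow\cdots\longrightarrow\cM_1\xrightarrow{\ \alpha\ }\cM_0.$$
We apply the functor $\bV$ and verify the hypotheses of Corollary \ref{chain}. By Proposition \ref{extend}, the induced maps on the first spaces of the pencils are given by $\varphi$ and $\alpha$ acting on forms.

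Hypothesis (a) is Proposition \ref{props}(a). For $1\leq i\leq n$, the subspace $\Ker\xi_2$ of $\bV(\cM_i)$ lies in $\ell\,T^{(2)}_{p^i-1}$ by Proposition \ref{props}(b). It is therefore killed by $\alpha$, by Proposition \ref{maps}(a). This is hypothesis (b).

For hypothesis (c), define forms $t_i\in T^{(1)}_{p^i-1}$ by $t_0=1$ and $t_i=s_1t_{i-1}^p$. The form $s_0t_n^{p^2}$ belongs to $T^{(1)}_{p^e}$, and so to the subspace $\Ker\xi_1$ of $\bV(F_*^e\cO_X)$. By (\ref{rules}) and Proposition \ref{maps},
$$\varphi\big(s_0t_n^{p^2}\big)=\ell t_n\qquad\text{and}\qquad\alpha(\ell t_i)=\ell t_{i-1}\quad(1\leq i\leq n).$$
Hence the composite sends $s_0t_n^{p^2}$ to $\ell\neq0$.

A decomposition of $F_*^e\cO_X$ into indecomposable bundles induces a direct sum decomposition of its pencil. By Corollary \ref{chain}, one of these bundles $\cN$ satisfies $\dim H^0(X,\cN(H))\geq n+1=e-1$. Proposition \ref{props}(c) gives $\rk\cN\geq e-3$.

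In general, write $F_*^e\cO_{X'}=\bigoplus_i\cN_i'$ with each $\cN_i'$ indecomposable. Since $\tau_*\cO_{X'}=\cO_X$, we have $F_*^e\cO_X=\bigoplus_i\tau_*\cN_i'$. By the Krull--Schmidt theorem, $\cN$ is a direct summand of some $\tau_*\cN_i'$, and this sheaf has the same rank as $\cN_i'$.
\end{proof}

\section{When does a del Pezzo surface have finite F-representation type?}

We first record the known positive cases in the form that we need.

\begin{proposition}\label{positive}
Let $Z$ be a smooth projective toric variety, or let $Z$ be the blow-up of $\PP^n$ at $n+2$ points in linearly general position, where $n\geq2$ and $p\geq n+1$. Then every section ring of $Z$ has FFRT, and $Z$ has GFFRT.
\end{proposition}

\begin{proof}
The Cox ring of a toric variety is a polynomial ring. In the second case the Cox ring is the ring of invariants of the additive group acting on $n+2$ vectors in $K^2$ \cite{Mu}. This is the ring of $\mathrm{SL}_2$-invariants of $n+3$ vectors, that is, the Pl\"ucker ring of $\mathrm{Gr}(2,n+3)$ \cite{DP}. In both cases the Cox ring has FFRT, in the second by Proposition \ref{known}(d). The section ring of $A$ is the sum of the components of the Cox ring whose degrees are multiples of $A$, so it is a graded direct summand. Now apply Proposition \ref{known}(c) and Remark \ref{ringtovar}.
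\end{proof}

\begin{theorem}\label{dP}
Let $Y$ be a del Pezzo surface of degree $d$ over $K$, and let $R$ be a section ring of $Y$.
\begin{enumerate}
\item[(a)] $Y$ has GFFRT if and only if $d\geq5$.
\item[(b)] If $d\leq4$, then neither $R$ nor its completion has FFRT.
\item[(c)] If $p\geq3$, then $R$ has FFRT if and only if $d\geq5$.
\end{enumerate}
\end{theorem}

\begin{proof}
Suppose that $d\leq4$. Then $Y$ is the blow-up of $\PP^2$ at $9-d\geq5$ distinct points, no three of which are collinear. So $Y$ has a birational morphism to a surface as in Notation \ref{N}, and it does not have GFFRT by Theorem \ref{main}. Part (b) follows from Remark \ref{ringtovar} and Proposition \ref{known}(a).

If $d\geq6$, then $Y$ is toric and Proposition \ref{positive} applies. If $d=5$, then $Y$ is the blow-up of $\PP^2$ at four points in general position. This surface has GFFRT by Hara's theorem \cite{H2}, and $R$ has FFRT for $p\geq3$ by Proposition \ref{positive}.
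\end{proof}

For $p>5$ del Pezzo surfaces are globally F-regular \cite{H1}. Thus Theorem \ref{dP} provides globally F-regular surfaces without GFFRT, and strongly F-regular isolated threefold singularities without FFRT. Some of the latter are hypersurfaces.

\begin{corollary}
Let $f\in K[x_0,\dots,x_3]$ define a smooth cubic surface.
\begin{enumerate}
\item[(a)] $K[\![x_0,\dots,x_3]\!]/(f)$ does not have FFRT.
\item[(b)] If $p>2$ and $t\geq1$, then
$$K[\![x_0,\dots,x_3,u_1,v_1,\dots,u_t,v_t]\!]/(f+u_1v_1+\dots+u_tv_t)$$
does not have FFRT.
\end{enumerate}
\end{corollary}

\begin{proof}
The ring in (a) is the completed anticanonical ring of a del Pezzo surface of degree three. Alhazmy \cite[Section 5.3]{Al} proves, for $p>2$ and a nonzero power series $f$ of order at least two, that the hypersurface $f+uv$ fails to have FFRT whenever the hypersurface $f$ does. This gives (b) by induction on $t$.
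\end{proof}

Smith and Van den Bergh proved that a strongly F-regular graded ring with FFRT has a simple ring of differential operators \cite[Theorem 4.2.1]{SV}. The next corollary shows that strong F-regularity alone is not enough, already for the cones over del Pezzo surfaces.

\begin{corollary}
If $R$ is a section ring of a del Pezzo surface of degree at most four, then the ring $D_K(R)$ of differential operators is not simple.
\end{corollary}

\begin{proof}
We have $D_K(R)=\bigcup_e\End_{R^{p^e}}(R)$ by \cite[Section 2.5]{SV}. Since $R$ is a domain which is finite over $R^p$, there is a nonzero $R^p$-linear map $\pi\colon R\to R^p\subseteq R$. If $D_K(R)$ were simple, we could write $1=\sum_ia_i\pi b_i$, where all $a_i$ and $b_i$ are $R^{p^e}$-linear for some $e\geq1$. Then $F_*^e(R)$ would be a direct summand of a finite direct sum of copies of $F_*^{e-1}(R)$. Applying $F_*$ repeatedly, the same would hold for $F_*^r(R)$ for all $r\geq e$. By the Krull--Schmidt theorem the completion of $R$ would have FFRT, contrary to Theorem \ref{dP}(b).
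\end{proof}

\section{The blow-up of $\PP^n$ at $n+3$ points does not have GFFRT}

Points of $\PP^n$ are in linearly general position if any $n+1$ or fewer of them are linearly independent.

\begin{theorem}\label{Pn}
Let $n\geq2$, let $Z$ be the blow-up of $\PP^n$ at $r$ points in linearly general position, and let $R$ be a section ring of $Z$.
\begin{enumerate}
\item[(a)] If $r\geq n+3$, then $Z$ does not have GFFRT and $R$ does not have FFRT.
\item[(b)] If $p\geq n+1$, then the following are equivalent: $Z$ has GFFRT; $R$ has FFRT; $r\leq n+2$.
\end{enumerate}
\end{theorem}

\begin{proof}
(a) Let $Q_1,\dots,Q_r$ be the points. Choose coordinates $x,y,z,t_6,\dots,t_{n+3}$ such that, for $6\leq i\leq n+3$, the only nonzero coordinate of $Q_i$ is $t_i$. The projection $(x:y:z)$ sends $Q_1,\dots,Q_5$ to five points $P_1,\dots,P_5$ of $\PP^2$, no three of which are collinear. Let $X$ be their blow-up. Let $\pi\colon U\to X$ be the induced rational map from $Z$, restricted to its domain of definition. The complement of $U$ in $Z$ has codimension at least two.

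We claim that $\pi_*\cO_U=\cO_X$. Let $\Omega\subseteq X$ be a nonempty open set, and let $h$ be a regular function on $\pi^{-1}(\Omega)$. Then $h$ has no pole along any prime divisor of $Z$ which dominates $X$. A hypersurface of $\PP^n$ which does not dominate $\PP^2$ is defined by a form in $x,y,z$. Hence $h=G/g$, where $G$ and $g$ are forms of the same degree $d$ and $g\in K[x,y,z]$.

For $6\leq i\leq n+3$, the exceptional divisor over $Q_i$ dominates $X$, and $g$ has multiplicity $d$ at $Q_i$. Therefore $G$ has multiplicity at least $d$ at $Q_i$, which means that it does not involve $t_i$. Thus $h$ is a rational function on $X$.

Every prime divisor of $X$ is dominated by a prime divisor of $Z$. For the strict transform of a plane curve we take the strict transform of the cone over it, and for $E_j$ we take the exceptional divisor over $Q_j$. So $h$ has no pole on $\Omega$, and the claim follows.

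Consequently $\pi_*\big((F_*^e\cO_Z)|_U\big)=F_*^e\cO_X$ for all $e$. Suppose that $Z$ has GFFRT, and let $\cN_1,\dots,\cN_s$ be the indecomposable summands of the sheaves $F_*^e\cO_Z$. Each $\pi_*(\cN_i|_U)$ is coherent, being a direct summand of some $F_*^e\cO_X$. Every $F_*^e\cO_X$ is a direct sum of copies of these $s$ sheaves. Hence $X$ has GFFRT, which contradicts Theorem \ref{main}. The assertion about $R$ follows from Remark \ref{ringtovar}.

(b) If $r\leq n+1$, then $Z$ is toric. So Proposition \ref{positive} applies whenever $r\leq n+2$, and part (a) covers the other values of $r$.
\end{proof}

\begin{remark}
We do not claim that the bound $e-3$ in Theorem \ref{main} is sharp. The proof depends on the conic fibrations of $X$, and it does not decide whether the cone over a smooth Fano hypersurface of dimension at least three and degree at least three can have FFRT.
\end{remark}

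\end{document}
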